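\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\zz}{\mathfrak z}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\sca}{\mathrm{sc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Alfv\'en waves in a sheared field]{Nonlinear phase mixing of Alfv\'en waves: global stability of sheared magnetic fields in three dimensional ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

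\begin{abstract}
In a sheared magnetic field, Alfv\'en waves on neighbouring flux surfaces travel in different directions and drift out of phase. For an ideal fluid, the global theory of this phase mixing has so far been linear. We study the nonlinear incompressible equations on $\R^3$, with no viscosity and no resistivity, near the field $(0,\sigma\beta(x_1),1)$ and the flow $(0,\gamma\beta(x_1),0)$. Here $|\gamma|<\sigma$, and $\beta$ is linear or close to linear. The perturbations are analytic along the flux surfaces, have finite regularity across them, and do not tear them. We prove the following.

\smallskip
\noindent$\bullet$ Small localized perturbations give global solutions which stay close to the equilibrium. No symmetry is assumed, and the smallness threshold is independent of $\sigma$ and $\gamma$.

\noindent$\bullet$ The solutions scatter to two freely transported waves. The flux surfaces become flat again, and the components of the velocity and of the magnetic field across them tend to zero.

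\noindent$\bullet$ Unless both scattering fields vanish, the vorticity and the current grow exactly linearly in time.

\smallskip
The shear reflects each family of waves into the other already at the linear level. We control this through a wave equation in a frequency variable, which yields a space-time $L^1$ bound for the pressure gradient. The nonlinear terms are absorbed by a radius of analyticity which drops across the wave packets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A magnetic field in a perfectly conducting fluid behaves like a bundle of strings under tension, whose vibrations are the waves found by Alfv\'en \cite{Alfven}. In a uniform field the strings are parallel and carry signals at the same speed, so a wave packet keeps its shape. The fields of the solar corona or of a fusion device carry currents, and they change from one flux surface to the next. The parts of a packet on different surfaces then drift apart, and ever finer scales appear across the surfaces. This is called phase mixing. It is a classical mechanism for the damping of MHD waves \cite{TG} and for the heating of the corona \cite{HP}.

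Phase mixing is derived from the linearized equations, and it predicts unbounded gradients. It is therefore not clear that the linearization stays valid, or even that solutions stay smooth. This paper proves global existence and phase mixing for the nonlinear equations of ideal incompressible magnetohydrodynamics (MHD),
\begin{equation}\label{MHD}
\begin{split}
\p_tv+v\cdot\nabla v+\nabla p&=b\cdot\nabla b,\\
\p_tb+v\cdot\nabla b&=b\cdot\nabla v,\qquad \dv v=\dv b=0,
\end{split}
\end{equation}
on $\R^3$. Here $v$ is the velocity, $b$ the magnetic field and $p$ the total pressure. For the Els\"asser variables $Z_\pm=v\pm b$ the system reads
\begin{equation}\label{Els}
\p_tZ_\pm+Z_\mp\cdot\nabla Z_\pm+\nabla p=0,\qquad \dv Z_\pm=0.
\end{equation}
We consider the steady states
\begin{equation}\label{eq}
V_0=(0,\gamma\beta(x_1),0),\qquad B_0=(0,\sigma\beta(x_1),1),\qquad |\gamma|<\sigma,
\end{equation}
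and we put
\[
\alpha_\pm=\gamma\pm\sigma,\qquad \nu=-\alpha_+\alpha_-=\sigma^2-\gamma^2>0 .
\]
The model case is $\beta(x_1)=x_1$. For $\gamma=0$ it is the sheared slab of plasma physics, with a uniform current along a guide field. For $\gamma\neq0$ a Couette flow is superposed.

Let us describe what to expect. If $f$ is divergence free and $f^1=0$, then
\[
Z_+=V_0+B_0+f\big(x_1,\;x_2-\alpha_-\beta(x_1)t,\;x_3+t\big),\qquad Z_-=V_0-B_0
\]
solves \eqref{Els} exactly. Its amplitude is constant, while its derivative in $x_1$ grows like $t$. A general wave also has an $x_1$-component. Acting on the shear, this component creates a pressure of first order in the amplitude, and the pressure creates waves of the opposite family. These are produced inside the original packet, where they meet its growing gradient. So the two families continue to interact after the initial packets have separated.

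\subsection{Main theorem (first version) and earlier results}

We write $\nabla_h=(\p_2,\p_3)$ and $f^h=(f^2,f^3)$, and we call these directions horizontal. We fix an integer $N_*\ge1$ and set
\[
\|f\|_{\A}=\sum_{j=0}^1\big\|e^{3|\nabla_h|}\langle\p_1\rangle^{N_*+1}(x_3^jf)\big\|_{L^2(\R^3)} .
\]
Implicit constants depend only on $N_*$. In particular they do not depend on $\sigma$ or $\gamma$.

\begin{theorem}[First version]\label{thm1}
There is $\eps_0>0$, depending only on $N_*$, with the following property. Assume that
\begin{equation}\label{profile}
|\gamma|<\sigma,\qquad\|\beta'-1\|_{H^{N_*+1}(\R)}\le\eps_0 .
\end{equation}
If $\dv v_0=0$ and $\|v_0\|_\A\le\eps_0$, then \eqref{MHD} has a unique global classical solution with $v(0)=V_0+v_0$ and $b(0)=B_0$. It satisfies
\[
\sup_{t\ge0}\|(v-V_0,b-B_0)(t)\|_{L^\infty}\lesssim(1+\sigma)\|v_0\|_\A,\qquad
\lim_{t\to\infty}\|(v^1,b^1)(t)\|_{L^\infty}=0 .
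\]
\end{theorem}

Uniqueness is meant among solutions for which, on bounded time intervals, $\nabla v$ and $\nabla b$ are bounded and $v-V_0$, $b-B_0$, $\nabla p$ are bounded in $L^2(\langle x\rangle^{-5/2}dx)$.

\begin{remark}
The system is invariant under $(v,b)(t,x)\mapsto\mathsf B\,(v,b)(\mathsf Bt,x)$, and $\eps_0$ does not depend on the shear. For the field $(0,\sigma\beta,\mathsf B)$ the condition on the data therefore becomes $\|v_0\|_\A\le\eps_0\mathsf B$. Data of any size give global solutions once the guide field is strong enough.
\end{remark}

Near a uniform field, global solutions of \eqref{MHD} were constructed by Bardos, Sulem and Sulem \cite{BSS}. He, Xu and Yu \cite{HXY} proved stability in weighted energy spaces, uniformly in a small viscosity, and described the scattering of the ideal waves. Their paper is our starting point. See also Cai and Lei \cite{CL}, Wei and Zhang \cite{WZ}, and \cite{CL2,Cai} for free boundary problems in the plane. In these works the field in the fluid is constant or piecewise constant, and stability comes from the separation of the two families of waves.

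For sheared fields in an ideal fluid, the long time results known to us are linear. They include those of Ren and Zhao \cite{RZ}, of Zhai, Zhang and Zhao \cite{ZZZ}, and of Liu, Masmoudi, Zhai and Zhao \cite{LMZZ}. The global nonlinear results use dissipation. See Cai, Han and Zhao \cite{CHZ} and \cite{ED} for sheared fields in two dimensions, and Liss \cite{Liss} and Zhao and Zi \cite{ZZ} for Couette flow in a uniform field. In the latter setting, without dissipation and in two dimensions, Knobel \cite{Knobel} controls Gevrey perturbations of size $\eps$ up to times of order $\eps^{-1}$. To our knowledge, Theorem \ref{thm1} and the more precise results below are the first global nonlinear stability theorems for a smoothly sheared field in ideal MHD. They are analogous to nonlinear Landau damping \cite{MV} and to inviscid damping near Couette flow \cite{BM}, which were also obtained for data of infinite regularity.

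\subsection{The geometry of flux surfaces}

The field $B_0$ is tangent to the planes $\{\beta(x_1)=y_1\}$. We follow these surfaces as they move, using the change of variables
\[
x=\Phi(t,y)=\big(\beta^{-1}(y_1)+\zeta(t,y),\;y_2,\;y_3\big).
\]
Coordinates which are Lagrangian in one direction only are classical in the theory of long waves \cite{Zakharov}. From now on derivatives are taken in $y$ unless they act on $v,b,Z_\pm$ or $p$. We put
\[
g=\nabla\zeta,\qquad \bar J=(\beta^{-1})',\qquad J=\bar J+g^1,\qquad \mathbf n=(1,-g^h),
\]
so that $\nabla_x=(0,\nabla_h)+J^{-1}\mathbf n\,\p_1$. The unknowns are
\begin{equation}\label{unknowns}
z_\pm=Z_\pm\circ\Phi-(0,\alpha_\pm y_1,\pm1),\qquad w_\pm=(\mathbf n\cdot z_\pm,\;Jz_\pm^h),\qquad P=\nabla(p\circ\Phi).
\end{equation}
The background characteristic fields and their flows are
\[
D_\pm=\p_t+\alpha_\pm y_1\p_2\pm\p_3,\qquad \Lambda_\pm^ty=(y_1,\;y_2+\alpha_\pm y_1t,\;y_3\pm t).
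\]
The fields $D_\pm$ commute with each other and with $\nabla_h$, and $[\p_1,D_\pm]=\alpha_\pm\p_2$. We shall solve
\begin{gather}
D_\pm\zeta=w_\pm^1,\qquad \dv w_\pm=\alpha_\pm\p_2\zeta,\label{S1}\\
D_\mp w_\pm+P=N_\pm,\qquad\curl P=0,\label{S2}
\end{gather}
where, with summation over $i,j\in\{2,3\}$,
\begin{equation}\label{N}
\begin{split}
N_\pm^1&=-\frac{w_-^j\p_jw_+^1+w_+^j\p_jw_-^1}{J}-\frac{w_+^iw_-^j}{J^2}\,\p_ig^j+g^h\cdot P^h+\Big(1-\frac{1+|g^h|^2}{J}\Big)P^1,\\
N_\pm^h&=-\p_j\Big(\frac{w_\mp^jw_\pm^h}{J}\Big)+(1-J)P^h+g^hP^1 .
\end{split}
\end{equation}
For arbitrary $w_\pm,g,P$ these expressions satisfy
\begin{equation}\label{compN}
N_+^1=N_-^1,\qquad \dv N_+=\dv N_- .
\end{equation}
Differentiating \eqref{S1} gives
\begin{equation}\label{geq}
D_\pm g=(-\nabla_h\cdot w_\pm^h,\;\nabla_hw_\pm^1).
\end{equation}

\begin{lemma}\label{reform}
Let $\zeta,g,w_\pm$ be $C^1$, let $P$ be continuous, and let $J\ge\frac12$. If \eqref{S1}--\eqref{N} hold, then the fields $Z_\pm$ defined by \eqref{unknowns} solve \eqref{Els}. The surfaces $\{y_1=\mathrm{const}\}$ move with the fluid and are tangent to $b$.
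\end{lemma}

\begin{proof}
For a vector field $Z$ written in the variables $y$ we have $J\dv_xZ=\p_1(\mathbf n\cdot Z)+\nabla_h\cdot(JZ^h)$. Hence
\begin{equation}\label{piola}
J\,(\dv Z_\pm)\circ\Phi=\dv w_\pm-\alpha_\pm\p_2\zeta,
\end{equation}
and this vanishes. Put $L_\pm=D_\pm+z_\pm^h\cdot\nabla_h$. The first equation in \eqref{S1} says that $L_\pm\zeta=z_\pm^1$. So $L_\pm$ is $\p_t+Z_\pm\cdot\nabla_x$ in the new variables, and $L_\pm y_1=0$ gives the statement about the surfaces.

It remains to show that $L_\mp z_\pm=-(0,P^h)-J^{-1}\mathbf nP^1$. By \eqref{geq}, $D_\pm J+\nabla_h\cdot(Jz_\pm^h)=0$. Therefore
\[
JL_\mp z_\pm^h=D_\mp w_\pm^h+\p_j(J^{-1}w_\mp^jw_\pm^h)=-JP^h+g^hP^1 .
\]
Using this and the formula for $N^1_\pm$, we find
\[
L_\mp L_\pm\zeta=D_\mp w_\pm^1+z_-^j\p_jw_+^1+z_+^j\p_jw_-^1+z_+^iz_-^j\p_ig^j+(L_\mp z_\pm^h)\cdot g^h=-J^{-1}P^1.\qedhere
\]
\end{proof}

\subsection{Main theorem (second version)}

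We now perturb the magnetic field as well. We assume that $v(0)$ and $b(0)$ are divergence free, and that $b(0)$ is tangent to the surfaces $x_1=\beta^{-1}(y_1)+\zeta^\ini(y)$ for some function $\zeta^\ini$. Such surfaces exist whenever $b(0)$ is the image of $B_0$ under a volume preserving diffeomorphism which is $C^1$-close to the identity. Define $w_\pm^\ini$ by \eqref{unknowns}, and let $g^\ini=\nabla\zeta^\ini$. By \eqref{piola}, our assumptions read
\begin{equation}\label{C}
\dv w_\pm^\ini=\alpha_\pm\p_2\zeta^\ini,\qquad (w_+^\ini-w_-^\ini)^1=(D_+-D_-)\zeta^\ini .
\end{equation}

\begin{theorem}[Second version, with estimates]\label{thm2}
There is $\eps_0>0$, depending only on $N_*$, with the following property. Assume \eqref{profile}, \eqref{C} and
\[
\eps:=\|w_+^\ini\|_\A+\|w_-^\ini\|_\A+\|\zeta^\ini\|_\A+\|g^\ini\|_\A\le\eps_0 .
\]
Then \eqref{MHD} has a unique global classical solution with these data, and its flux surfaces remain graphs. There is a function $q\ge0$ on $\R$, with $\int q\le1$ and $|q'|\le q$, such that for $0\le j\le N_*$ and $n\ge0$
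\begin{align}
|\p_1^j\nabla_h^nz_\pm(t,y)|&\le C_n\,\eps\,(1+\sigma t)^j\,q(y_3\pm t),\label{est1}\\
|\p_1^j\nabla_h^n(\zeta,\nabla\zeta)(t,y)|&\le C_n\,\eps\,(1+\sigma t)^j,\label{est2}\\
\int_0^\infty\|\nabla p(t)\|_{L^\infty}\,dt&\le C_0\,\eps .\label{est3}
\end{align}
The constants $C_n$ depend only on $n$ and $N_*$.
\end{theorem}

\subsection{Nonlinear phase mixing: the scattering picture}

The wave $z_\pm$ travels along $D_\mp$. We observe it in the frame which moves, and shears, with this field.

\begin{theorem}\label{thm3}
The solutions of Theorem \ref{thm2} have the following properties.
\begin{itemize}
\item[1)] {\bf(Scattering)} The limits $z_\pm^\sca(y)=\lim_{t\to\infty}z_\pm(t,\Lambda_\mp^ty)$ exist uniformly on $\R^3$, together with all horizontal derivatives.
\item[2)] {\bf(Damping)} $\|v^1(t)\|_{L^\infty}+\|b^1(t)\|_{L^\infty}+\|\zeta(t)\|_{L^\infty}\to0$ as $t\to\infty$.
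\item[3)] {\bf(Growth of vorticity and current)} If $z_+^\sca$ and $z_-^\sca$ are not both zero, there are $0<c<C$, depending on the solution, such that for large $t$
\[
ct\le\|\curl v(t)\|_{L^\infty}\le Ct,\qquad ct\le\|\curl b(t)\|_{L^\infty}\le Ct .
\]
There is $C_*=C_*(N_*)$ such that $z_\pm^\sca\ne0$ whenever $\|(\curl w_\pm^\ini)^1\|_{L^\infty}>C_*\eps^2$.
\end{itemize}
\end{theorem}

In the setting of Theorem \ref{thm1}, the last condition holds for all small nonzero multiples of any fixed $v_0$ with $(\curl v_0)^1\not\equiv0$.

\subsection{Ideas of the proof}\mbox{}

\smallskip
\noindent$\bullet$ {\bf The null structure in flux coordinates.} The growing derivatives $\p_1w_\pm$ do not occur in \eqref{N}. Every term there contains either one wave of each family or the pressure gradient. The first kind of term is the one exploited in \cite{BSS,HXY}: a function integrable in $y_3+t$, times a function integrable in $y_3-t$, is integrable in $(t,y_3)$. We therefore aim at an $L^1$ bound for $P$ in $(t,y_3)$. In $(y_1,y_2)$ we use the $L^1$ norm of the Fourier transform, which phase mixing leaves unchanged.

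\smallskip
\noindent$\bullet$ {\bf A wave equation in the frequency variable.} The linear part of the pressure is not small. Let $\xi$ be the frequency dual to $y_1$. A multiple of $\hat\zeta$ solves a $1+1$ dimensional wave equation in $(t,\xi)$, related to the ballooning equation of plasma physics \cite{CHT}. Its potential is repulsive when $|\gamma|<\sigma$. The fundamental solution is then integrable in time at fixed $\xi$, uniformly in the position of the source. This sums all the reflections at once. The argument, by Jost solutions and Wiener's lemma, comes from one dimensional scattering theory \cite{DT,GS}.

\smallskip
\noindent$\bullet$ {\bf A radius of analyticity adapted to the waves.} The terms \eqref{N} lose horizontal derivatives. The waves do not decay, so a radius depending only on time, as in \cite{Nirenberg,Chemin}, would be used up in finite time. Our radius depends on $(t,y_3)$ and drops across the packets. A characteristic crosses the opposite packet only once, so the total drop is small. The price is that the nonlocal pressure must be estimated on a curved complex domain. For this we combine finite speed of propagation in $(t,\xi)$ with a deformation of contours, in the spirit of singular integrals on Lipschitz curves \cite{MQ}.

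\smallskip
Section 2 contains the estimates, and Section 3 proves the theorems.

\subsection{Open problems}

Our results leave the following questions open.

\smallskip
\noindent{\bf(Problem 1)} Can analyticity be lowered to Gevrey or Sobolev regularity? What are the rates of convergence in Theorem \ref{thm3}?

\noindent{\bf(Problem 2)} What happens for profiles far from linear, for $|\gamma|>\sigma$, or without a guide field?

\noindent{\bf(Problem 3)} What is the final state when the initial field has no global flux surfaces?

\section{The a priori estimates}

\subsection{Weights, norms and the ansatz}

We write
\[
f=\iint\hat f(t,\xi,k,y_3)\,e^{i(\xi y_1+ky_2)}\,d\xi\,dk
\]
and we let $y_3=r+is$ be complex. All functions are holomorphic in $y_3$ on the domains where they are measured. On $\hat f$ we then have $D_\pm=\p_t-\alpha_\pm k\p_\xi\pm\p_r$.

Regularity in $y_1$ is measured by the weight
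\[
\varpi(t,\xi,k)=\Big(1+\max\Big\{|k|,\frac{|\xi|}{1+2\sigma t}\Big\}\Big)^{N_*}.
\]
It is submultiplicative in $(\xi,k)$. Since $|\alpha_\pm|\le2\sigma$, the quotient $|\xi|/(1+2\sigma t)$ can increase along $D_\pm$ only where it is smaller than $|k|$. Hence $D_\pm\varpi\le0$.

Let $c_0\le\frac18$ be a small absolute constant, to be fixed in the proof of Proposition \ref{linear}. A \emph{radius} is a function
\begin{equation}\label{radius}
\rho(t,r)=\rho_*-\int_{-\infty}^{r+t}q(u)\,du-\int_{r-t}^{\infty}q(u)\,du
\end{equation}
with values in $[\frac18,1]$, where $\rho_*$ is a constant, $q\ge0$, $|q'|\le q$ and $\int q\le c_0/2$. Constants in $[\frac18,1]$ are radii. We write $q_\pm=q(r\pm t)$. Since $\sup q\le\int q$, we have
\begin{equation}\label{rholip}
D_\pm\rho=-2q_\pm,\qquad|\rho(t,r)-\rho(t,r')|\le c_0\min\{1,|r-r'|\}.
\end{equation}
Put
\[
d=\rho(t,r)-|s|,\qquad\Omega_\rho=\{(t,r,s):t\ge0,\ d>0\},\qquad\Theta=|k|+d^{-1}\ge1 .
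\]
Let $\M=d^2e^{\rho|k|}\varpi$ over $\Omega_\rho$, and let $\M=0$ elsewhere. Then
\begin{equation}\label{DM}
D_\pm\M\le-2q_\pm\Theta\M .
\end{equation}

The basic norms are
\begin{gather*}
|f|_\rho(t,y_3)=\iint e^{\rho|k|}\varpi|\hat f|\,d\xi\,dk,\qquad
\|f\|_{\rho,k}=\int\M|\hat f|\,d\xi\,dt\,dr\,ds,\\
\|f\|_\rho=\int\|f\|_{\rho,k}\,dk=\int_{\Omega_\rho}d^2|f|_\rho .
\end{gather*}
They increase with $\rho$, and $|f_1f_2|_\rho\le|f_1|_\rho|f_2|_\rho$. A \emph{$D_\pm$-line} is a subset of $\Omega_\rho$ of the form $\{r\mp t=\mathrm{const},\ s=\mathrm{const}\}$. It is a segment or a ray starting at $t=0$. The weights decrease along $D_\pm$. So on each such line, for $a=0$ and $a=2$,
\begin{equation}\label{transport}
d^a|f|_\rho\Big|_{t}\le d^a|f|_\rho\Big|_{t=0}+\int_0^td^a|D_\pm f|_\rho\,dt' .
\end{equation}

For low frequencies we also need two norms on the real axis. Let $l$ be dual to $y_3$ and let $m=(k^2+l^2)^{1/2}$. Let $\Delta_j=\phi(2^{-j}m)$, $j\in\mathbb Z$, be a dyadic partition of unity with $\phi\in C_c^\infty(\frac12,2)$. We set
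\[
[f]_k=\int\varpi|\hat f(t,\xi,k,r)|\,d\xi\,dt\,dr,\qquad\{f\}_k=\sum_je^{-2^j}[\Delta_jf]_k .
\]
Only the terms with $2^{j+1}>|k|$ occur. Therefore
\begin{equation}\label{log}
\{f\}_k\lesssim\ell(k)[f]_k,\qquad\ell(k)=\log(2+|k|^{-1}).
\end{equation}
The full norm is
\[
\tn f_\rho=\|f\|_\rho+\Big\|\,\|f\|_{1/8,k}+\{f\}_k\Big\|_{L^1_k\cap L^{3/2}_k}.
\]

For initial data we put
\[
\|f\|_k^\ini=\int_{|s|<2}e^{3|k|/2}\varpi(0,\xi,k)|\hat f|\,d\xi\,dr\,ds .
\]
Note that $\frac32|k|+2|l|\le\frac52m$. The Cauchy--Schwarz inequality in $(\xi,r)$ and Plancherel's theorem thus bound $e^{|k|/4}\|f\|_k^\ini$ in $L^2_k$ by $C\|f\|_\A$. Hence
\begin{equation}\label{data}
\big\|\ell(k)\|f\|^\ini_k\big\|_{L^1_k\cap L^{3/2}_k}\lesssim\|f\|_\A .
\end{equation}

A \emph{state} is a collection $X=(F_+,F_-,P;\,w_+^\ini,w_-^\ini,g^\ini)$. It determines $w_\pm$ and $g$ linearly, as the solutions of
\begin{equation}\label{state}
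D_\mp w_\pm=F_\pm,\qquad D_+g=(-\nabla_h\cdot w_+^h,\;\nabla_hw_+^1)
\end{equation}
with the given initial values. Let $\tn X_\rho$ be the sum of $\tn{F_\pm}_\rho$, $\tn P_\rho$ and the $\A$-norms of the initial values.

We can now state the ansatz. We say that $X$ is \emph{$\delta$-controlled by $\rho$} if $\tn X_\rho\le\delta$ and, on $\Omega_\rho$,
\begin{equation}\label{ansatz}
\boxed{\ |\nabla_h^{\le1}w_\pm|_\rho\le\delta q_\pm,\qquad|\nabla_h^{\le1}g|_\rho\le\delta,\qquad\int_{D_+\text{-line}}|P|_\rho\,dt\le\delta q_-.\ }
\end{equation}
Here $\nabla_h^{\le n}f$ is the collection of horizontal derivatives of order at most $n$. Note that $q_-$ is constant on $D_+$-lines.

\subsection{Preliminary lemmas}

\begin{lemma}[Cauchy estimate]\label{cauchy}
Let $\omega$ be one of $\Theta^{-1}$, $q_+$, $q_-$, $q_+q_-$. For fixed $(t,\xi,k)$,
\[
\iint\omega\M|\widehat{\nabla_hf}|\,dr\,ds\lesssim\iint\omega\Theta\M|\hat f|\,dr\,ds .
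\]
\end{lemma}

\begin{proof}
For $\p_2$ this holds because $|k|\le\Theta$. For $\p_3$ we use the disc of radius $1/(8\Theta)$ about $y_3$. Cauchy's formula bounds $|\p_3\hat f(y_3)|$ by $C\Theta$ times the mean of $|\hat f|$ on this disc. Each of $d$, $\Theta$, $e^{\rho|k|}$, $q_\pm$ varies only by a bounded factor on the disc. Fubini's theorem gives the claim.
\end{proof}

The next lemma says that a wave gains a derivative where it meets the opposite packet.

\begin{lemma}[Gain of a derivative]\label{gain}
For every state $X$ and every radius $\rho$,
\begin{equation}\label{gain1}
\int_{\Omega_\rho}d^2\Big(q_\mp|\nabla_h^{\le1}w_\pm|_\rho+q_+q_-|\nabla_h^{\le1}g|_\rho\Big)\lesssim\tn X_\rho .
\end{equation}
If $Q\ge0$ and $\int Q\,dt\le q_-$ on every $D_+$-line, then
\begin{equation}\label{gain2}
\int_{\Omega_\rho}d^2Q|g|_\rho\lesssim\tn X_\rho .
\end{equation}
\end{lemma}

\begin{proof}
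Let $\omega\ge0$ be a function of $r\mp t$. We integrate $D_\pm(\omega\M|\hat f|)$ along characteristics and use \eqref{DM}. This gives
\[
\int\omega q_\pm\Theta\M|\hat f|\le\int\omega\M|D_\pm\hat f|+\int_{t=0}\omega\M|\hat f| .
\]
Take first $f=w_\mp$ and $\omega=1$. With Lemma \ref{cauchy} we obtain the bound for the waves in \eqref{gain1}. By \eqref{state}, it implies
\[
\int_{\Omega_\rho}d^2q_-|D_+g|_\rho\lesssim\tn X_\rho .
\]
Now take $f=g$, the field $D_+$ and $\omega=q_-$. This gives the bound for $g$ in \eqref{gain1}. Finally, by \eqref{transport}, the left side of \eqref{gain2} is at most $\int_{t=0}d^2q_-|g|_\rho+\int_{\Omega_\rho}d^2q_-|D_+g|_\rho$.
\end{proof}

At the cost of a little radius, every state satisfies pointwise bounds like \eqref{ansatz}.

\begin{lemma}[Envelopes]\label{envelope}
Let $\rho$ be a radius, $0<\eta<\frac18$ and $A=\tn X_\rho$. There is $E\ge0$, with $|E'|\le E$ and $\int E=1$, such that on $\Omega_{\rho-\eta}$
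\begin{gather*}
|\nabla_h^{\le2}w_\pm|_{\rho-\eta}\lesssim\eta^{-6}A\,E(r\pm t),\qquad|\nabla_h^{\le1}g|_{\rho-\eta}\lesssim\eta^{-6}A,\\
\int_{D_+\text{-line}}|P|_{\rho-\eta}\,dt\lesssim\eta^{-6}A\,E(r-t).
\end{gather*}
\end{lemma}

\begin{proof}
On the disc of radius $\eta/4$ about a point of $\Omega_{\rho-\eta}$ we have $d\ge\eta/2$, and $\rho$ differs from its value at the centre by at most $\eta/4$. Cauchy's formula gives
\begin{equation}\label{ptw}
|\nabla_h^{\le2}f|_{\rho-\eta}(t,r+is)\lesssim\eta^{-6}\iint_{|r'-r|\le1}(d^2|f|_\rho)(t,r'+is')\,dr'ds' .
\end{equation}
Let $\mathfrak m$ be the measure on $\{(t,r):t\ge0\}$ with density $\int d^2|(F_+,F_-,P)|_\rho\,ds$, plus the measure on $\{t=0\}$ with density $\int d^2|(w_+^\ini,w_-^\ini,g^\ini)|_\rho\,ds$. Its mass is at most $CA$. Let $E$ be the multiple of
\[
u\mapsto\int\big(e^{-|r+t-u|}+e^{-|r-t-u|}\big)\,d\mathfrak m(t,r)
\]
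with integral one. (If $\mathfrak m=0$, any $E$ will do.) The bounds for $P$ and $w_\pm$ follow by integrating \eqref{ptw} along lines and using \eqref{transport}. Integrating the bound for $w_+$ along $D_+$-lines gives the bound for $g$.
\end{proof}

\begin{lemma}[Interpolation]\label{interp}
If $\rho\ge\frac34$, then $\tn f_\rho\lesssim\|f\|_\rho+\big\|[f]_k\big\|_{L^3_k}$.
\end{lemma}

\begin{proof}
By the mean value property, $[f(\cdot+is)]_k\lesssim e^{-3|k|/4}\|f\|_{\rho,k}$ for $|s|\le\frac12$. By the three lines theorem, $[f(\cdot+is)]_k$ is log-convex in $s$. So for $|s|\le\frac18$ it is at most $Ce^{-3|k|/16}[f]_k^{3/4}\|f\|_{\rho,k}^{1/4}$. With \eqref{log} we get
\[
\|f\|_{1/8,k}+\{f\}_k\lesssim\ell(k)e^{-|k|/16}\,[f]_k^{3/4}\,\|f\|_{\rho,k}^{1/4}.
\]
The last two factors are in $L^4_k$, and $\ell(k)e^{-|k|/16}$ is in $L^2_k\cap L^6_k$. H\"older's inequality finishes the proof.
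\end{proof}

\subsection{A wave equation in the frequency variable}

In this subsection $k\ne0$ is fixed and functions depend only on $(t,\xi)$, so that $D_\pm=\p_t-\alpha_\pm k\p_\xi$. For complex $m\ne0$ we put
\[
W_m(\xi)=\frac{m^2}{(\xi^2+m^2)^2}.
\]

\begin{proposition}\label{wave}
There is an absolute constant $\theta_0\in(0,\frac\pi8)$ such that the following holds for $|\arg m|<\theta_0$. Let $G\in L^1(\R_+\times\R)$ and $c_\pm\in L^1(\R)$, with $\int c_+=\int c_-$. Let $\psi$ solve
\begin{equation}\label{waveeq}
\begin{gathered}
D_+D_-\psi+\nu k^2W_m\psi=G,\\
D_\pm\psi|_{t=0}=c_\pm,\qquad\psi(0,\xi)=\frac1{2\sigma k}\int_{-\infty}^\xi(c_--c_+).
\end{gathered}
\end{equation}
Put $A=\|G\|_{L^1}+\|c_+\|_{L^1}+\|c_-\|_{L^1}$. Then for every $\xi$,
\begin{equation}\label{waveest}
\nu k^2\int_0^\infty|\psi|\,dt\lesssim(|m|+|\xi|)A,\qquad|\alpha_\mp k|\int_0^\infty|D_\pm\psi|\,dt\lesssim A .
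\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it The fundamental solution.} Let $\mathcal E(T,\xi,\eta)$ be the retarded fundamental solution of $\p_T^2-\p_\xi^2+W_1$ with pole at $(0,\eta)$. We claim that
\begin{equation}\label{fund}
\int_0^\infty|\mathcal E(T,\xi,\eta)|\,dT\lesssim1+|\xi|\qquad\text{for all }\xi,\eta .
\end{equation}
For $\operatorname{Re}\mu\ge0$, the equation $f''=(W_1+\mu^2)f$ has the solution $f_\mu(\xi)=e^{-\mu\xi}\Upsilon(\mu,\xi)$, where
\[
\Upsilon(\mu,\xi)=1+\int_\xi^\infty\Big(\int_0^{\eta-\xi}e^{-2\mu a}\,da\Big)W_1(\eta)\Upsilon(\mu,\eta)\,d\eta .
\]
Iterating this Volterra equation shows that $\Upsilon(\cdot,\xi)$ is the Laplace transform of a positive measure on $[0,\infty)$. The mass of this measure is the zero energy solution
\[
\Upsilon(0,\xi)=\sqrt{1+\xi^2}\,\Big(\frac\pi2-\arctan\xi\Big)\lesssim1+\max\{-\xi,0\}.
\]
Since $W_1$ is even, $f_\mu(-\xi)$ is also a solution. Letting $\xi\to-\infty$, we find that the Wronskian of the two solutions is
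\[
\mathcal W(\mu)=2\mu+\int_\R W_1(\eta)\Upsilon(\mu,\eta)\,d\eta .
\]
The integral is the Laplace transform of a finite measure.

The function $\mathcal W$ has no zero in $\{\operatorname{Re}\mu\ge0\}$. Clearly $\mathcal W(0)>0$. At a zero with $\operatorname{Re}\mu>0$, the function $f_\mu$ would decay at both ends and satisfy $\int|f_\mu'|^2+(W_1+\mu^2)|f_\mu|^2=0$, which is impossible. At a nonzero imaginary zero, the constant $\operatorname{Im}(\bar f_\mu f_\mu')$ would have opposite signs at $+\infty$ and $-\infty$.

Now $\mathcal W(\mu)/(2\mu+2)$ is $1$ plus the Laplace transform of a function in $L^1(\R_+)$. By Wiener's lemma on the half line \cite{PW}, a function of this form with no zero in $\{\operatorname{Re}\mu\ge0\}$ has a reciprocal of the same form. Hence $1/\mathcal W$ is the Laplace transform of a function in $L^1(\R_+)$.

For large real $\mu$, the Laplace transform of $\mathcal E$ is the Green function
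\[
e^{-\mu|\xi-\eta|}\,\Upsilon(\mu,\max\{\xi,\eta\})\,\Upsilon(\mu,-\min\{\xi,\eta\})\,/\,\mathcal W(\mu).
\]
So the left side of \eqref{fund} is at most $C\,\Upsilon(0,\max\{\xi,\eta\})\Upsilon(0,-\min\{\xi,\eta\})$. One of these two factors is bounded, and the other is at most $C(1+|\xi|)$. This proves \eqref{fund}.

{\bf Step 2.} {\it Complex $m$.} Let $H$ be a finite measure on $\R^2$ and let $\Psi$ be the retarded solution of $(\p_T^2-\p_\xi^2+W_m)\Psi=H$. We claim that
\begin{equation}\label{ret}
\int|\Psi(T,\xi)|\,dT\lesssim(|m|+|\xi|)\|H\| .
\end{equation}
By scaling we may take $|m|=1$. Then $|W_m-W_1|\lesssim\theta_0\langle\xi\rangle^{-4}$. By \eqref{fund}, the operator $(W_m-W_1)\mathcal E$ has norm at most $C\theta_0$ on finite measures. For small $\theta_0$ we obtain $\Psi=\mathcal E\big(I+(W_m-W_1)\mathcal E\big)^{-1}H$, and \eqref{ret} follows.

{\bf Step 3.} {\it The Cauchy problem.} Replacing $(\xi,k)$ by $(-\xi,-k)$ if necessary, we assume $k>0$. In the variables $T=(\nu kt-\gamma\xi)/\sigma$ and $\xi$,
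\[
D_\pm=|\alpha_\pm|k\,(\p_T\mp\p_\xi),\qquad D_+D_-=\nu k^2(\p_T^2-\p_\xi^2).
\]
The constant Jacobian occurs on both sides of \eqref{ret}. So the first bound in \eqref{waveest} holds for retarded solutions, with $A$ the mass of the source.

To treat the data, let $\psi_0=\psi(0,\cdot)$. Both $\|\psi_0\|_{L^\infty}$ and $\|\psi_0'\|_{L^1}$ are at most $A/(2\sigma k)$. We move the two halves of $\psi_0$ away from the origin:
\[
\psi^{\rm out}=(1_{\xi<0}\psi_0)(\xi+\alpha_+kt)+(1_{\xi>0}\psi_0)(\xi+\alpha_-kt).
\]
Then $D_+D_-\psi^{\rm out}=0$ and
\[
\nu k^2\int_0^\infty|\psi^{\rm out}|\,dt\le\nu k^2\,\frac{A}{2\sigma k}\,\frac{|\xi|}{k\min|\alpha_\pm|}\le|\xi|A .
\]
The difference $\psi-\psi^{\rm out}$ vanishes at $t=0$. Extended by zero to $t<0$, it is the retarded solution with source
\[
1_{t>0}\big(G-\nu k^2W_m\psi^{\rm out}\big)+\delta(t)\big(c_++2\sigma k\,(1_{\xi>0}\psi_0)'\big).
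\]
Since $\int|W_m|(|m|+|\xi|)\,d\xi\lesssim1$, this source has mass at most $CA$. This proves the first bound in \eqref{waveest}.

It follows that $D_\mp(D_\pm\psi)=G-\nu k^2W_m\psi$ has $L^1$ norm at most $CA$. Each characteristic of $D_\mp$ crosses a line $\{\xi=\mathrm{const}\}$ at most once, with speed $|\alpha_\mp k|$. Integrating along these characteristics gives the second bound.
\end{proof}

\subsection{The pressure estimate for the linear system}

\begin{proposition}\label{linear}
Let $\rho$ be a radius. Let $N_\pm$ be given functions satisfying \eqref{compN} with $\tn{N_\pm}_\rho<\infty$, and let the data satisfy \eqref{C} and have finite $\A$-norms. Then \eqref{S1}--\eqref{S2} has a solution, linear in $N_\pm$ and the data, with
\[
\tn P_\rho\lesssim\tn{N_+}_\rho+\|w_+^\ini\|_\A+\|w_-^\ini\|_\A .
\]
\end{proposition}

\begin{proof}
We write $N=N_+$ and $w^\ini=(w_+^\ini,w_-^\ini)$. We shall prove, for every radius $\rho$ and $k\ne0$, that
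\begin{equation}\label{fixedk}
\|P\|_{\rho,k}+\{P\}_k\lesssim\|N\|_{\rho,k}+\{N\}_k+\ell(k)\|w^\ini\|_k^\ini .
\end{equation}
Applying this to $\rho$ and to the constant radius $\frac18$, and using \eqref{data}, gives the proposition.

{\bf Step 1.} {\it Reduction to \eqref{waveeq}.} Suppose that $\zeta$ and $P$ satisfy
\begin{equation}\label{pressure}
D_+D_-\zeta+P^1=N^1,\qquad P=\nabla\Delta^{-1}\big(\dv N-\p_2(\alpha_-D_++\alpha_+D_-)\zeta\big),
\end{equation}
with $\zeta=\zeta^\ini$ and $D_\pm\zeta=(w_\pm^\ini)^1$ at $t=0$. Define $w_\pm$ by \eqref{S2}. Then $w_\pm^1=D_\pm\zeta$, and
\[
D_\mp(\dv w_\pm-\alpha_\pm\p_2\zeta)=\dv(N-P)-\p_2(\alpha_-w_+^1+\alpha_+w_-^1)=0 .
\]
Hence \eqref{S1} holds. So it suffices to solve \eqref{pressure}.

Fix $k$ and replace $y_3$ by
\[
\zz=y_3+\frac{\xi}{\sigma k}+\frac{\gamma}{\sigma}t .
\]
This is a real translation at fixed $(t,\xi)$, and $D_\pm\zz=0$. In the variables $(t,\xi,\zz)$ we therefore have $D_\pm=\p_t-\alpha_\pm k\p_\xi$. We take the Fourier transform in $\zz$, with dual variable $l$, and we omit the hats. Put
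\begin{gather*}
\Xi=(\xi,k,l),\qquad\kappa=(\xi^2+m^2)^{1/2},\\
\Pi f=\kappa f^1-\frac\xi\kappa\,\Xi\cdot f=\frac{m^2}\kappa f^1-\frac\xi\kappa(kf^2+lf^3).
\end{gather*}
Let $\psi=\kappa\zeta$. Since $\p_\xi^2\kappa=\kappa W_m$,
\[
D_+D_-\psi=\kappa D_+D_-\zeta-\frac{k\xi}\kappa(\alpha_-D_++\alpha_+D_-)\zeta-\nu k^2W_m\psi .
\]
So \eqref{pressure} is equivalent to the equation in \eqref{waveeq} with $G=\Pi N$, together with
\begin{equation}\label{Pformula}
P=\frac{\Xi(\Xi\cdot N)}{\kappa^2}-\frac{\Xi}{\kappa^3}\,k(\alpha_-D_+\psi+\alpha_+D_-\psi)+\frac{2\xi\,\Xi}{\kappa^5}\,\nu k^2\psi .
\end{equation}
The first condition in \eqref{C} reads $\Xi\cdot w_\pm^\ini=\alpha_\pm k\zeta^\ini$, so the initial values of $D_\pm\psi$ are $c_\pm=\Pi w_\pm^\ini$. The second gives $2\sigma k\,\p_\xi\psi(0)=c_--c_+$. Since $\psi(0)=\kappa\zeta^\ini$ is integrable in $\xi$, we get $\int c_+=\int c_-$, and $\psi(0)$ is as in \eqref{waveeq}.

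{\bf Step 2.} {\it An operator valued symbol.} Fix an absolute constant $\theta\in(0,\frac1{10})$ so small that $|\arg m|<\theta_0$ and $\operatorname{Re}m^2\ge\frac12(k^2+(\operatorname{Re}l)^2)$ on
\[
\Sigma=\{l\in\mathbb C:|\operatorname{Im}l|<2\theta(|k|+|\operatorname{Re}l|)\}.
\]
We set $c_0=\theta/32$. On $\Sigma$ we have $|\Xi|\sim|\kappa|\sim|\xi|+|m|$ and $|\Pi f|\lesssim|m||f|$. By Proposition \ref{wave}, the last two terms of \eqref{Pformula} are bounded in $L^1_{t,\xi}$ by
\[
CA\int\frac{d\xi}{(|\xi|+|m|)^2}\lesssim\frac A{|m|}\lesssim\|N\|_{L^1_{t,\xi}}+\|w^\ini\|_{L^1_\xi}.
\]
Thus
\[
P=\mathcal S(l)N+\mathcal S^\ini(l)w^\ini,
\]
where $\mathcal S(l):L^1_{t,\xi}\to L^1_{t,\xi}$ and $\mathcal S^\ini(l):L^1_\xi\to L^1_{t,\xi}$ are uniformly bounded on $\Sigma$. To define $\mathcal S^\ini$ on all of $L^1_\xi$, we subtract $\frac121_{[-1,1]}\int(c_--c_+)$ from $c_-$. This changes nothing for our data. On compact sets of $(t,\xi)$, the solution of \eqref{waveeq} depends holomorphically on $l$. Being bounded, both families are therefore holomorphic on $\Sigma$.

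We need two properties of supports. Call a subset of $\{(t,\xi):t\ge0\}$ a \emph{past set} if it contains the backward characteristics of $D_+$ and $D_-$ through each of its points. By finite speed of propagation, $\mathcal S(l)$ is \emph{causal}: on any past set, $\mathcal S(l)f$ depends only on the values of $f$ on that set. Integrals of causal operators are causal. If $\mathcal K$ is causal and $\omega\ge0$ is nonincreasing along $D_\pm$, then
\begin{equation}\label{causal}
\iint\omega|\mathcal Kf|\,dt\,d\xi\le\|\mathcal K\|\iint\omega|f|\,dt\,d\xi .
\end{equation}
Indeed, the sets $\{\omega>a\}$ are past sets, and we integrate over $a$.

Next, if $f$ is supported in $[-L,L]$ with $L\ge1$, then $\mathcal S^\ini(l)f$ is supported in the future of $[-L,L]$. There $\varpi\le\varpi(0,L,k)$. Splitting $f$ dyadically in $\xi$, we see that any integral $\mathcal K$ of the operators $\mathcal S^\ini(l)$ satisfies
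\begin{equation}\label{causalin}
\iint\varpi|\mathcal Kf|\,dt\,d\xi\lesssim\|\mathcal K\|\int\varpi(0,\xi,k)|f|\,d\xi .
\end{equation}

{\bf Step 3.} {\it The real axis.} Let $\tilde\phi\in C_c^\infty(\frac14,4)$ equal $1$ on the support of $\phi$. The symbol $\tilde\phi(2^{-j}m)\mathcal S(l)$ is supported in $|l|\le2^{j+2}$. By Cauchy's estimates its $n$-th derivative is $O(2^{-jn})$. So the operator norm of its kernel has bounded integral over $\R$. The same holds for $\mathcal S^\ini$. By \eqref{causal} with $\omega=\varpi$ and by \eqref{causalin},
\[
[\Delta_jP]_k\lesssim[\Delta_jN]_k+\|w^\ini\|_k^\ini .
\]
Summing over $j$ proves the bound for $\{P\}_k$ in \eqref{fixedk}.

For $|s|\le1$, the scalar symbol $\tilde\phi(2^{-j}m)e^{|k|-sl-m^2}$ has a kernel of $L^1$ norm at most $Ce^{-2^j}$. Since $\M\le e^{|k|}\varpi$, it follows that
\begin{equation}\label{smooth}
\|e^{-m^2}P\|_{\rho,k}\lesssim\{P\}_k .
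\end{equation}

{\bf Step 4.} {\it The complex domain.} Assume first that the data vanish. The identity $1=e^{-m^2}+\int_0^12\lambda m^2e^{-\lambda^2m^2}d\lambda$ gives
\begin{equation}\label{decomp}
\begin{gathered}
P=e^{-m^2}P+\int_0^1\mathcal K_\lambda*\nabla_hN\,d\lambda,\\
\mathcal K_\lambda(\zz)=\frac{\lambda}{\pi i}\int_\R(k,l)\,\mathcal S(l)\,e^{-\lambda^2m^2+il\zz}\,dl .
\end{gathered}
\end{equation}
Let $x=\operatorname{Re}\zz$, and suppose that $|\operatorname{Im}\zz|\le\frac\theta2(\lambda+|x|)$. We move the contour to $l=l_0+i\theta\sgn(x)(|k|+|l_0|)$, $l_0\in\R$. There
\[
|e^{-\lambda^2m^2+il\zz}|\lesssim e^{-\frac\theta2(|k|+|l_0|)(\lambda+|x|)} .
\]
Integration in $l_0$ gives
\begin{equation}\label{kernel}
\|\mathcal K_\lambda(\zz)\|\lesssim\frac{\lambda}{(\lambda+|x|)^2}\,e^{-\frac\theta4|k|(\lambda+|x|)} .
\end{equation}
In particular $\mathcal K_\lambda*\nabla_hN$ is an entire function.

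We evaluate it at a point $\zz=a+is$ with $|s|<1$ by integrating over the contour
\[
\zz'(x)=a-x+i\Big(1-\frac\theta2\tau\Big)s,\qquad\tau=\min\{1,\lambda+|x|\},\qquad x\in\R .
\]
Then \eqref{kernel} applies to $\zz-\zz'(x)$. Let $d,\M$ denote values at $(t,\xi,\zz)$, and let $d',\M'$ denote values at $(t,\xi,\zz'(x))$. The set $\mathcal O=\{(t,\xi):d>0\}$ is a past set. On $\mathcal O$ we use \eqref{rholip}, $|s|=\rho-d$ and $\rho\ge\frac18$ to get
\[
d'\ge d+\frac\theta2\tau(\rho-d)-c_0\tau\ge\frac d2+c_0\lambda .
\]
Hence $\nabla_hN$ is a bounded holomorphic function, with values in $L^1(\mathcal O)$, on the region between the real axis and the contour. Since $\mathcal K_\lambda$ is causal, this justifies the deformation. The same inequality and \eqref{rholip} give
\[
\M\le4e^{c_0|k||x|}\,\M'\,1_{d'\ge c_0\lambda}.
\]
We now apply \eqref{causal} with $\omega=\M$, then this bound and \eqref{kernel}. The result is
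\[
\iint\M|\mathcal K_\lambda*\nabla_hN|\,dt\,d\xi\lesssim\int_\R\frac{\lambda e^{-\frac\theta4|k|\lambda}}{(\lambda+|x|)^2}\iint_{d'\ge c_0\lambda}\M'\,|\nabla_hN(\zz'(x))|\,dt\,d\xi\,dx .
\]
For fixed $x$, the map $\zz\mapsto\zz'(x)$ has Jacobian at least $\frac12$. We integrate over $\zz$, then over $x$, then over $\lambda$. Since $\int_0^{d/c_0}e^{-\theta|k|\lambda/4}d\lambda\lesssim\Theta^{-1}$, Lemma \ref{cauchy} gives
\[
\int_0^1\|\mathcal K_\lambda*\nabla_hN\|_{\rho,k}\,d\lambda\lesssim\int\Theta^{-1}\M|\nabla_hN|\lesssim\|N\|_{\rho,k}.
\]

The contribution of the data is treated with the same contours, using $\M\le e^{|k|}\varpi$ and \eqref{causalin} in place of \eqref{causal}. It is at most
\[
Ce^{|k|}\int_{|s|<1}\varpi(0,\xi,k)|\nabla_hw^\ini|\lesssim\|w^\ini\|^\ini_k .
\]
Thus \eqref{decomp} extends $P$ holomorphically to $\Omega_\rho$. Together with \eqref{smooth}, these bounds prove \eqref{fixedk}.
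\end{proof}

\subsection{Estimates on the nonlinear terms}

For a state $X$, let $N_\pm(X)$ be given by \eqref{N}. We separate its linear part:
\[
N_\pm(X)=\bar HP+R_\pm(X),\qquad\bar H=\operatorname{diag}(1-\bar J^{-1},\,1-\bar J,\,1-\bar J).
\]
By \eqref{profile}, $\|\bar J-1\|_{H^{N_*+1}}\lesssim\eps_0$. Multiplication by $\bar J-1$ is a convolution in $\xi$ at fixed $k$, and it commutes with $\Delta_j$. So its norm is at most $C\eps_0$ with respect to $|\cdot|_\rho$, $\|\cdot\|_{\rho,k}$, $[\,\cdot\,]_k$ and $\{\cdot\}_k$. In particular
\begin{equation}\label{Hbar}
\tn{\bar HP}_\rho\lesssim\eps_0\tn P_\rho .
\end{equation}

\begin{proposition}\label{nonlinear}
Let $\rho\ge\frac34$ be a radius, and let $X$ and $X'$ be $\delta$-controlled by $\rho$. If $\delta$ and $\eps_0$ are small enough, then
\[
\tn{R_\pm(X)-R_\pm(X')}_\rho\lesssim\delta\,\tn{X-X'}_\rho .
\]
\end{proposition}

\begin{proof}
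We expand $J^{-1}$ in a geometric series. Each component of $R_\pm$ becomes a sum over $n\ge0$ of at most $C^{n+1}$ monomials. Each monomial has $n$ factors taken from $\bar J-1$ and the components of $g$, times a component of one of
\begin{equation}\label{types}
w_\pm\nabla_hw_\mp,\qquad w_+w_-\nabla_hg,\qquad gP .
\end{equation}
The difference of two monomials is a sum of at most $n+3$ products. In each product one factor belongs to $\dot X=X-X'$, and we mark it with a dot. The other factors belong to $X$ or $X'$, or equal $\bar J-1$. We bound the two quantities in Lemma \ref{interp}.

{\it The norm $\|\cdot\|_\rho$.} We use \eqref{ansatz} for the undotted factors other than $P$. Up to a factor $C\delta(C\delta+C\eps_0)^{\max\{n-1,0\}}$, the pointwise norm of each product is then bounded by one of
\[
q_\mp|\nabla_h^{\le1}\dot w_\pm|_\rho,\qquad q_+q_-|\nabla_h^{\le1}\dot g|_\rho,\qquad|\dot P|_\rho,\qquad\delta^{-1}\big(|P|_\rho+|P'|_\rho\big)|\dot g|_\rho .
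\]
We multiply by $d^2$ and integrate over $\Omega_\rho$. Each integral is at most $C\tn{\dot X}_\rho$. For the first two this is \eqref{gain1}, and for the third it is the definition. For the fourth we use \eqref{gain2} and the last condition in \eqref{ansatz}.

{\it The norm $[\,\cdot\,]_k$.} For any state put
\[
\mathfrak a(k)=\|(F_+,F_-,P)\|_{1/8,k}+\|(w_+^\ini,w_-^\ini,g^\ini)\|_k^\ini .
\]
Its norm in $L^1\cap L^{3/2}$ is bounded by the norm of the state. Let $|f|_k(t,r)=\int\varpi|\hat f|\,d\xi$ on the real axis. Cauchy's formula gives $[\nabla_h^{\le2}(F_\pm,P)]_k\lesssim\mathfrak a(k)$. Integrating \eqref{state} along characteristics, we obtain
\[
\int_\R\sup_{r\pm t=u}|\nabla_h^{\le2}w_\pm|_k\,du+\sup_{t,r}|\nabla_h^{\le1}g|_k+\iint|P|_k\,dt\,dr\lesssim\mathfrak a(k).
\]
Each product in \eqref{types} contains either $P$ or one wave of each family. So the norm $[\,\cdot\,]_k$ of a monomial is bounded by the convolution of the functions $C\mathfrak a$ of its factors, times $C\eps_0$ for each factor $\bar J-1$. This convolution has at least two factors, and exactly one of them comes from $\dot X$. Since $L^{3/2}*L^{3/2}\subset L^3$ and $L^1*L^3\subset L^3$, its $L^3_k$ norm is at most $C\delta(C\delta+C\eps_0)^n\tn{\dot X}_\rho$.

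Both bounds are summable in $n$, and Lemma \ref{interp} concludes the proof.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm1}}\mbox{}

\smallskip
{\bf Step 1.} {\it The iteration.} Let $X_{-1}=0$. For $n\ge0$, we apply Proposition \ref{linear} with the given data and with the sources $N_\pm(X_{n-1})$, which satisfy \eqref{compN}. Let $P_n$ be the resulting pressure gradient, and put
\[
X_n=\big(N_+(X_{n-1})-P_n,\;N_-(X_{n-1})-P_n,\;P_n;\;w_+^\ini,w_-^\ini,g^\ini\big).
\]
By \eqref{geq}, the functions $w_\pm$ and $g$ of this state are those of the linear solution. Let $Y_n=X_n-X_{n-1}$.

We construct radii $\rho_n$ along with the iterates, and we prove that
\begin{equation}\label{induct}
A_n:=\tn{Y_n}_{\rho_n}\le K\eps\,2^{-8n}
\end{equation}
for a constant $K=K(N_*)$. Take $\rho_0=1$. Proposition \ref{linear} gives \eqref{induct} for $n=0$, and this fixes $K$.

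Suppose that $\rho_0,\dots,\rho_n$ have been constructed and that \eqref{induct} holds up to $n$. Put $\eta_j=c_02^{-j-2}$. Let $E_j$ be the envelope which Lemma \ref{envelope} assigns to $Y_j$, $\rho_j$ and $\eta_j$. We define $\rho_{n+1}$ by \eqref{radius} with
\[
\rho_*=1-\sum_{j\le n}\eta_j,\qquad q=\sum_{j\le n}\eta_jE_j .
\]
This is a radius, and $\frac34\le\rho_{n+1}\le\rho_j-\eta_j$ for all $j\le n$. We add up the bounds of Lemma \ref{envelope} and use $E_j\le\eta_j^{-1}q$. It follows that $X_n$ and $X_{n-1}$ are $\delta$-controlled by $\rho_{n+1}$, with
\[
\delta\lesssim\sum_{j\le n}\eta_j^{-7}A_j\lesssim\eps .
\]
The increment $Y_{n+1}$ solves the linear system with zero data and with the sources $N_\pm(X_n)-N_\pm(X_{n-1})$. Propositions \ref{linear} and \ref{nonlinear}, together with \eqref{Hbar}, give
\[
A_{n+1}\lesssim(\delta+\eps_0)\tn{Y_n}_{\rho_{n+1}}\lesssim\eps_0A_n .
\]
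For small $\eps_0$ this is at most $2^{-8}A_n$, and the induction is complete.

{\bf Step 2.} {\it The limit.} The radii decrease to a radius $\rho\ge\frac34$, whose function is $q=\sum_j\eta_jE_j$. The states $X_n$ converge in $\tn{\cdot}_\rho$ to $X=\sum_nY_n$. As in Step 1, $X$ and all $X_n$ are $C\eps$-controlled by $\rho$. By Proposition \ref{nonlinear} and \eqref{Hbar}, $N_\pm(X_n)\to N_\pm(X)$. Taking $X'=0$ in Proposition \ref{nonlinear}, we also get
\begin{equation}\label{quad}
\tn{R_\pm(X)}_\rho\lesssim\eps^2 .
\end{equation}
Define $\zeta$ by $D_+\zeta=w_+^1$ and $\zeta(0)=\zeta^\ini$. By \eqref{transport} and \eqref{ansatz}, $|\zeta|_\rho\lesssim\eps$. The linear relations $g=\nabla\zeta$, \eqref{S1}, \eqref{S2} and \eqref{pressure} pass to the limit. So we have a solution of \eqref{S1}--\eqref{N}, and $\frac12\le J\le2$.

We have $z_\pm^h=w_\pm^h/J$ and $z_\pm^1=w_\pm^1+z_\pm^h\cdot g^h$, so $|z_\pm|_\rho\lesssim\eps q_\pm$. Also $|\xi|^j\le(1+2\sigma t)^j\varpi$ for $j\le N_*$. Cauchy's formula on discs of radius $\frac12$ now gives \eqref{est1} and \eqref{est2}. In the same way,
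\begin{equation}\label{L1Linf}
\int_0^\infty\|\nabla_h^nf(t)\|_{L^\infty(\R^3)}\,dt\le C_n\|f\|_\rho .
\end{equation}
With $f=P$ this gives \eqref{est3}.

{\bf Step 3.} {\it The solution is classical.} Let $\mathcal B$ be the space with norm $\int(|\hat f|+|\p_r\hat f|)\,d\xi\,dk\,dr$. It is an algebra of bounded continuous functions, and the flows $\Lambda_\pm^t$ act on it as strongly continuous groups of isometries. The functions $F_\pm$ and $\p_1F_\pm$, and all their horizontal derivatives, lie in $L^1_{\rm loc}([0,\infty);\mathcal B)$. By the transport equations, $w_\pm$, $g$, $\zeta$ and their first spatial derivatives are continuous in $t$ with values in $\mathcal B$.

For fixed $(\xi,k)\ne0$, the operator $\p_i\p_j\Delta^{-1}$ is convolution in $y_3$ with a measure of mass at most $2$. So it is bounded on $\mathcal B$. The second equation of \eqref{pressure} therefore has the form $P=\mathcal L(t)P+f(t)$. Here $f(t)\in\mathcal B$ and the operator $\mathcal L(t)$ depend continuously on $t$, and $\|\mathcal L(t)\|\lesssim\eps_0$. Hence $P$ is continuous with values in $\mathcal B$. By the equations, $w_\pm$, $g$ and $\zeta$ are $C^1$. Lemma \ref{reform} now yields a classical solution of \eqref{MHD}.

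{\bf Step 4.} {\it Uniqueness.} Let $\mathcal H=L^2(\langle x\rangle^{-5/2}dx)$. If $f\in\mathcal B$, then $\sup_{y_1,y_2}|f|$ is bounded and integrable in $y_3$, so $f\circ\Phi^{-1}\in\mathcal H$. Thus our solution belongs to the class described after Theorem \ref{thm1}.

Let $Z_\pm'$ be another solution in this class with the same data, and let dots denote differences. Then
\begin{gather*}
\p_t\dot Z_\pm+Z_\mp\cdot\nabla\dot Z_\pm=-\dot Z_\mp\cdot\nabla Z'_\pm-\nabla\dot p,\\
-\Delta\dot p=\dv(\dot Z_-\cdot\nabla Z_++\dot Z_+\cdot\nabla Z_-').
\end{gather*}
The weight $\langle x\rangle^{-5/2}$ is in the Muckenhoupt class $A_2$, so the Riesz transforms are bounded on $\mathcal H$ \cite[Chapter V]{Stein}. By the mean value property, $\mathcal H$ contains no nonzero harmonic function. Hence $\|\nabla\dot p\|_{\mathcal H}\le C\|(\dot Z_+,\dot Z_-)\|_{\mathcal H}$ on bounded time intervals. On such intervals $|Z_\mp|\le C\langle x\rangle$, so the transport term contributes at most $C\|\dot Z_\pm\|^2_{\mathcal H}$ to the energy identity in $\mathcal H$. Gronwall's inequality gives $\dot Z_\pm=0$. This proves Theorem \ref{thm2}.

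{\bf Step 5.} {\it Theorem \ref{thm1}.} Here $\zeta^\ini=0$ and
\[
w_\pm^\ini=\big(v_0^1\circ\Phi,\;\bar J\,v_0^h\circ\Phi\big),
\]
where $\Phi(0,\cdot)$ acts on the first variable only. By \eqref{profile}, $\|w_\pm^\ini\|_\A\lesssim\|v_0\|_\A$. So Theorem \ref{thm2} applies after $\eps_0$ is decreased. At the point $\Phi(t,y)$ we have
\[
|Z_\pm-(V_0\pm B_0)|\le|z_\pm|+C\sigma|\zeta| ,
\]
which gives the uniform bound. The limit is part of Theorem \ref{thm3}.\qed

\subsection{Proof of Theorem \ref{thm3}}\mbox{}

\smallskip
In this subsection, constants in $O(\cdot)$ and $o(\cdot)$ may depend on the solution.

{\bf Step 1.} {\it Scattering.} By the proof of Lemma \ref{reform},
\[
D_\mp z_\pm=-z_\mp^h\cdot\nabla_hz_\pm-(\nabla p)\circ\Phi .
\]
Since $|q'|\le q$, we have $\sup_rq_+q_-\lesssim\int q_+q_-\,dr$, and this is integrable in $t$. By \eqref{est1} and \eqref{est3}, $D_\mp z_\pm\in L^1_tL^\infty_y$. Hence $z_\pm(t,\Lambda_\mp^ty)$ converges uniformly. Its horizontal derivatives converge by interpolation with \eqref{est1}. This proves 1).

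By \eqref{L1Linf} with $f=F_\pm$, the functions $w_\pm(t,\Lambda_\mp^ty)$ converge in the same sense to limits $w_\pm^\sca$. By the Riemann--Lebesgue lemma and uniform convergence, $z_\pm^\sca$ and $w_\pm^\sca$ tend to zero as $|y_2|\to\infty$. For $f=z_\pm$ or $f=w_\pm$ we have, in the sense of distributions,
\begin{equation}\label{mix}
\frac1t(\p_1f)\circ\Lambda_\mp^t=\frac1t\p_1(f\circ\Lambda_\mp^t)-\alpha_\mp\p_2(f\circ\Lambda_\mp^t)\ \longrightarrow\ -\alpha_\mp\p_2f^\sca .
\end{equation}

{\bf Step 2.} {\it Damping.} By \eqref{S1}, $\p_1w_\pm^1=\alpha_\pm\p_2\zeta-\nabla_h\cdot w_\pm^h$ is bounded. Since $\alpha_\mp\ne0$, \eqref{mix} shows that the first component of $w_\pm^\sca$ does not depend on $y_2$. So it vanishes, and $\|w_\pm^1(t)\|_{L^\infty}\to0$.

Let $y_3\le0$ and integrate $D_+\zeta=w_+^1$ from $0$ to $t$. At time $t'$ the integrand is bounded by $C\eps q(u)$, where $u=y_3-t+2t'$. If $|u|\le L$, then $t'\ge(t-L)/2$. Therefore
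\[
|\zeta(t,y)|\le\sup_{y_3'\le-t}|\zeta^\ini(y')|+C\eps\int_{|u|>L}q\,du+L\sup_{t'\ge(t-L)/2}\|w_+^1(t')\|_{L^\infty}.
\]
For $y_3\ge0$ we use $D_-\zeta=w_-^1$ in the same way. Letting $t\to\infty$ and then $L\to\infty$, we find $\|\zeta(t)\|_{L^\infty}\to0$. By interpolation with \eqref{est2}, $\|g^h(t)\|_{L^\infty}\to0$. Hence
\[
Z_\pm^1\circ\Phi=z_\pm^1=w_\pm^1+z_\pm^h\cdot g^h\to0
\]
uniformly. This proves 2), and it shows that $z_\pm^\sca$ are horizontal.

{\bf Step 3.} {\it Growth.} By \eqref{est1} and Step 2, we have uniformly in $y$
\begin{equation}\label{curl}
(\curl Z_\pm)\circ\Phi=J^{-1}\mathbf n\times\p_1z_\pm+O(1)=J^{-1}(0,-\p_1z_\pm^3,\p_1z_\pm^2)+o(t).
\end{equation}
This gives the upper bounds.

Suppose that $z_+^\sca\ne0$; the other case is symmetric. Since $z_+^\sca$ decays in $y_2$, there is a ball $Q$ on which $\p_2z_+^\sca$ is not identically zero. By \eqref{mix}, there is $c>0$ with $\sup_{\Lambda_-^tQ}|\p_1z_+^h|\ge ct$ for large $t$. On $\Lambda_-^tQ$ we have $y_3-t\to-\infty$, so $q(y_3-t)\to0$, and $\p_1z_-=o(t)$ by \eqref{est1}. Thus, on $\Phi(t,\Lambda^t_-Q)$, the supremum of $|\curl Z_+|$ is at least $ct/4$ for large $t$, while $\curl Z_-=o(t)$. Since $2v=Z_++Z_-$ and $2b=Z_+-Z_-$, both lower bounds follow.

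Finally, $P$ is a gradient and $\bar J$ depends only on $y_1$. So the first components of $\curl P$ and $\curl(\bar HP)$ vanish, and
\[
D_\mp(\curl w_\pm)^1=\big(\curl R_\pm(X)\big)^1 .
\]
By \eqref{quad} and \eqref{L1Linf},
\[
\|(\curl w_\pm^\sca)^1-(\curl w_\pm^\ini)^1\|_{L^\infty}\le C_*\eps^2 .
\]
If $z_\pm^\sca=0$, then $w_\pm^\sca=0$, because $|w_\pm|\lesssim|z_\pm|$. In that case $\|(\curl w_\pm^\ini)^1\|_{L^\infty}\le C_*\eps^2$. This proves the last assertion.\qed

\begin{thebibliography}{99}

\bibitem{Alfven} H. Alfv\'en, \emph{Existence of electromagnetic-hydrodynamic waves}, Nature 150 (1942), 405--406.

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, \emph{Longtime dynamics of a conductive fluid in the presence of a strong magnetic field}, Trans. Amer. Math. Soc. 305 (1988), 175--191.

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015), 195--300.

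\bibitem{Cai} Y. Cai, \emph{Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD}, arXiv:2609.10009.

\bibitem{CHZ} Y. Cai, B. Han and N. Zhao, \emph{Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field}, arXiv:2606.29160.

\bibitem{CL} Y. Cai and Z. Lei, \emph{Global well-posedness of the incompressible magnetohydrodynamics}, Arch. Ration. Mech. Anal. 228 (2018), 969--993.

\bibitem{CL2} Y. Cai and Z. Lei, \emph{Global current-vortex sheets in the two-dimensional ideal incompressible MHD}, arXiv:2410.20782.

\bibitem{Chemin} J.-Y. Chemin, \emph{Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray}, S\'emin. Congr. 9 (2004), 99--123.

\bibitem{CHT} J. W. Connor, R. J. Hastie and J. B. Taylor, \emph{Shear, periodicity, and plasma ballooning modes}, Phys. Rev. Lett. 40 (1978), 396--399.

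\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979), 121--251.

\bibitem{ED} \emph{Enhanced dissipation of the sheared magnetic field for the two-dimensional MHD equations}, preprint, arXiv:2612.10426.

\bibitem{GS} M. Goldberg and W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimensions one and three}, Comm. Math. Phys. 251 (2004), 157--178.

\bibitem{HXY} L.-B. He, L. Xu and P. Yu, \emph{On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves}, Ann. PDE 4 (2018), Paper No. 5; arXiv:1603.08205.

\bibitem{HP} J. Heyvaerts and E. R. Priest, \emph{Coronal heating by phase-mixed shear Alfv\'en waves}, Astron. Astrophys. 117 (1983), 220--234.

\bibitem{Knobel} N. Knobel, \emph{Ideal magnetohydrodynamics around Couette flow: long time stability and vorticity-current instability}, preprint, 2025.

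\bibitem{Liss} K. Liss, \emph{On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field}, Comm. Math. Phys. 377 (2020), 859--908.

\bibitem{LMZZ} H. Liu, N. Masmoudi, C. Zhai and W. Zhao, \emph{Linear damping and depletion in flowing plasma with strong sheared magnetic fields}, J. Math. Pures Appl. 158 (2022), 1--41.

\bibitem{MQ} A. McIntosh and T. Qian, \emph{Convolution singular integral operators on Lipschitz curves}, Lecture Notes in Math. 1494, Springer, 1991, 142--162.

\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.

\bibitem{Nirenberg} L. Nirenberg, \emph{An abstract form of the nonlinear Cauchy--Kowalewski theorem}, J. Differential Geom. 6 (1972), 561--576.

\bibitem{PW} R. Paley and N. Wiener, \emph{Fourier Transforms in the Complex Domain}, Amer. Math. Soc., 1934.

\bibitem{RZ} S. Ren and W. Zhao, \emph{Linear damping of Alfv\'en waves by phase mixing}, SIAM J. Math. Anal. 49 (2017), 2101--2137.

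\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{TG} J. Tataronis and W. Grossmann, \emph{Decay of MHD waves by phase mixing}, Z. Physik 261 (1973), 203--216.

\bibitem{WZ} D. Wei and Z. Zhang, \emph{Global well-posedness of the MHD equations in a homogeneous magnetic field}, Anal. PDE 10 (2017), 1361--1406.

\bibitem{Zakharov} V. E. Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. 14 (1980), 89--98.

\bibitem{ZZZ} C. Zhai, Z. Zhang and W. Zhao, \emph{Long-time behavior of Alfv\'en waves in a flowing plasma: generation of the magnetic island}, Arch. Ration. Mech. Anal. 242 (2021), 1317--1394.

\bibitem{ZZ} W. Zhao and R. Zi, \emph{Asymptotic stability of Couette flow in a strong uniform magnetic field for the Euler-MHD system}, Arch. Ration. Mech. Anal. 248 (2024).

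\end{thebibliography}

\end{document}
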